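# Interior Regularity of Viscous Compressible Flows in Terms of the Density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove interior regularity theorems for arbitrary weak solutions of the three-dimensional barotropic compressible Navier–Stokes equations, with hypotheses on the density only. No energy inequality, initial regularity, boundary condition or smallness of the velocity is assumed. Consider the region where the density is locally bounded above and away from zero. For all physical viscosities, a point of this region is regular if and only if the density is equicontinuous along the particle paths near it. In particular, the velocity is Hölder continuous near every point at which the density is continuous and positive. The region contains no singular points if $\lambda<7\mu$. For all other viscosities its singular points form a set of parabolic dimension strictly less than one.

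## 1. Introduction

A viscous barotropic fluid in an open set $\Omega\subset\mathbb R^3$ obeys

$$
\begin{cases}\partial_t\rho+\operatorname{div}(\rho u)=0,\\ \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)-Lu+\nabla P(\rho)=\rho f,\end{cases}
\qquad Lu=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u. \tag{1.1}
$$

Here $\rho\ge0$ is the density, $u$ is the velocity and $f$ is a bounded force. The pressure $P$ is any continuous function that is $C^1$ on $(0,\infty)$, for example $a\rho^\gamma$. The viscosities are constants with

$$\mu>0,\qquad 3\lambda+2\mu\ge0. \tag{1.2}$$

For $P=a\rho^\gamma$ with $\gamma>3/2$, global weak solutions with large data were constructed by Lions [13] and by Feireisl, Novotný and Petzeltová [5]. Smooth solutions can break down. Merle, Raphaël, Rodnianski and Szeftel [14] found solutions whose density becomes infinite, and Gu and Huang [7] treat the heat-conducting system. The question is then which quantities must degenerate at a singularity.

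For strong solutions this has been studied through blowup criteria. Huang, Li and Xin [9] proved the analogue of Ponce's criterion [15]: the deformation tensor cannot belong to $L^1_tL^\infty_x$ up to a blowup time. When $\lambda<7\mu$, an upper bound for the density suffices, by Sun, Wang and Zhang [17] and Huang, Li and Xin [10]. Wen and Zhu [19] extended this to $\lambda<29\mu/3$. The criteria known for general viscosities involve the velocity as well [3, 10]. Among them, the closest to our result is that $\operatorname{div}u\in L^1_tL^\infty_x$ suffices in the absence of vacuum [10].

These results continue a solution that is already regular, under hypotheses on the whole domain. They do not locate the singularities, and they do not give the regularity of a general weak solution. Our purpose is to do both.

**Definition 1.1.** A *weak solution* in $\Omega\times(0,T)$ is a distributional solution of (1.1) with $\rho,P(\rho)\in L^1_{loc}$ and

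$$\sqrt\rho\,u\in L^\infty(0,T;L^2(B)),\qquad u\in L^2(0,T;H^1(B))\qquad\text{for all balls }B\Subset\Omega .$$

A point of $\Omega\times(0,T]$ is *regular* if $u$ is essentially bounded near it, and *singular* otherwise. We write $\Sigma$ for the set of singular points, and $\mathcal G$ for the set of points near which $\log\rho$ is essentially bounded.

This class contains the solutions of [5, 13]. It also contains the strong solutions of the Cauchy, Dirichlet and Navier-slip problems in [9], with $T$ the maximal time of existence. Vacuum is allowed outside $\mathcal G$.

**Definition 1.2.** Let $Q=B\times(t_1,t_2)$. A *family of particle paths* in $Q$ is a finite measure $\eta$ on absolutely continuous curves $X:[t_1,t_2]\to\mathbb R^3$ such that:

- for a.e. $t$, the distribution of $X(t)$, restricted to $B$, is $\rho(x,t)\,dx$;
- for $\eta$-a.e. $X$, we have $\dot X(t)=u(X(t),t)$ for a.e. $t$ with $X(t)\in B$.

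A *segment* is the restriction of $X$ to an interval $[s,t]\subset(t_1,t_2)$ on which it stays in $B$.

Such families exist near every point of $\mathcal G$. Along a segment, $-\int\operatorname{div}u\,d\tau$ is the increment of $\log\rho$ (Lemma 2.1). For a strong solution one may take the usual flow.

Our main result is the following.

**Theorem 1.1.** *Assume (1.2) and let $M\ge1$. There is $\varepsilon_0=\varepsilon_0(M,\lambda/\mu)>0$ with the following property. Let $(\rho,u)$ be a weak solution, and let $Q=B\times(t_1,t_2)$, $B\Subset\Omega$, be a cylinder in which $0<\underline\rho\le\rho\le M\underline\rho$.*

*(i) Suppose that, for some family of particle paths in $Q$ and some $\varepsilon\in(0,\varepsilon_0]$, all segments of almost every path satisfy*

$$\Big|\int_s^t\operatorname{div}u\,(X(\tau),\tau)\,d\tau\Big|\le\varepsilon. \tag{1.3}$$

*Then $u$ is locally Hölder continuous in $B\times(t_1,t_2]$. The same holds with (1.3) replaced by*

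$$\Big|\int_s^t\operatorname{curl}u\,(X(\tau),\tau)\,d\tau\Big|\le\varepsilon. \tag{1.4}$$

*(ii) Conversely, suppose that $u$ is bounded in $Q$. Then each point of $B\times(t_1,t_2]$ has a neighbourhood in which the integral in (1.3) is at most $C|t-s|^{\beta}$, for some $C,\beta>0$. This holds for almost every path of every family.*

Thus a point of $\mathcal G$ is regular exactly when $\log\rho$ is equicontinuous along the particle paths near it. Without any condition along paths we have the following.

**Theorem 1.2.** *Assume (1.2) and put $\kappa=\sqrt{2+\lambda/\mu}$. For every weak solution, $u$ is locally Hölder continuous in $\mathcal G\setminus\Sigma$. If $\lambda<7\mu$, then $\Sigma\cap\mathcal G=\emptyset$. If $\lambda\ge7\mu$, then the parabolic Hausdorff dimension of $\Sigma\cap\mathcal G$ is at most*

$$\frac{\kappa-3}{\kappa-1}<1 .$$

**Corollary 1.3.** *Assume (1.2). A point $z_0\in\Omega\times(0,T]$ is regular in each of the following cases:*

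- *$\rho$ has a finite positive essential limit at $z_0$;*
- *$z_0\in\mathcal G$, and $\operatorname{div}u$ or $\operatorname{curl}u$ belongs to $L^1_tL^\infty_x$ near $z_0$.*

Indeed, (1.3) or (1.4) then holds in a small cylinder, by Lemma 2.1.

**Remark 1.1.** The theorems classify the interior singular points of any weak solution, and of a strong solution at its blowup time. Near such a point one of three things happens.

1. The density is unbounded.
2. The density is not bounded away from zero.
3. We have $\lambda\ge7\mu$, and arbitrarily short segments undergo a net change of volume of a fixed size, while arbitrarily short segments undergo a net rotation of a fixed size.

The integrals in (1.3) and (1.4) are signed, and no spatial continuity of $\rho$ is required.

**Remark 1.2.** For incompressible flow, formally $\lambda=\infty$, condition (1.3) always holds. Yet finite energy solutions with a smooth force can blow up, by the construction of OpenAI; see Lei and Ren [11]. So Theorem 1.1 has no incompressible counterpart. For finite $\lambda$, no singularity of (1.1) can form while the density stays close enough to a constant.

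**Remark 1.3.** The dimension in Theorem 1.2 is smaller than the bound one of Caffarelli, Kohn and Nirenberg [2]. Their suitability assumption is not needed, because the local energy equality holds automatically in $\mathcal G$ (Lemma 2.2).

**Remark 1.4.** The lower bound on $\rho$ cannot simply be omitted. The pair $\rho=0$, $u=a(t)$, with $a\in L^2\setminus L^\infty$, is a weak solution. We do not treat boundary points, and we do not decide whether the third alternative in Remark 1.1 occurs.

We describe the method. After removing the pressure as in [17], one wants a bound for the velocity $v$ in $L^\infty_tL^p_x$ with $p>3$. In the $L^p$ estimate used in [8, 10, 17], the only obstruction is the term $\int|v|^{p-2}|\operatorname{div}v|^2$. This is where $\lambda<7\mu$ enters. Our new estimate, Proposition 4.2, shows that (1.3) makes this term a small fraction of the dissipation, however large $v$ is.

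To prove it, we follow a particle and zoom in to the scale at which the local Reynolds number becomes small. At that scale $\nabla v$ is close to a constant matrix, and (1.3) forces its trace to be small. The scale is then controlled by a maximal function, taken along the path, of the weighted gradient of $v$.

Zooming in along trajectories is an idea of Vasseur [18], and maximal functions along incompressible flows were developed by Yang [20]. The compactness argument in Section 3 follows Lin [12].

Sections 2 and 3 contain the preliminaries and the linear theory. Theorems 1.1 and 1.2 are proved in Sections 4 and 5.

## 2. Preliminaries

Write $Q_r(z)=B_r(x)\times(t-r^2,t)$ for $z=(x,t)$, and $Q_r=Q_r(0)$. We denote the mean value by $\operatorname{avg}$.

**Lemma 2.1.** *Let $\log\rho$ be bounded in $B\times I$, and let $B'\Subset B$ be a concentric ball. Then $B'\times I$ carries a family of particle paths. For any family, along the segments of almost every path, $\log\rho$ agrees a.e. with an absolutely continuous function whose derivative is $-\operatorname{div}u$.*

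*Proof.* Take $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline{B'}$. Put $\mathcal A=B\setminus\overline{B'}$ and $q=\rho u\cdot\nabla\chi$. Choose $c(t)\ge1$ with $c'=-\operatorname{avg}_{\mathcal A}q$. Let $\mathfrak b(t)\in H^1_0(\mathcal A)$ be the Bogovskii solution of $\operatorname{div}\mathfrak b=q-\operatorname{avg}_{\mathcal A}q$.

Then $\tilde\rho=\chi\rho+c1_{\mathcal A}$ and $\tilde m=\chi\rho u-\mathfrak b$ solve the continuity equation in $\mathbb R^3\times I$, and $\iint|\tilde m|^2/\tilde\rho<\infty$. The superposition principle [1, Theorem 8.2.1] says that such a solution is the distribution at time $t$ of a measure on integral curves of $\tilde m/\tilde\rho$. This is the required family.

Next, suppose that smooth functions $F_n$ satisfy $F_n\to F$ and $(\partial_t+u\cdot\nabla)F_n\to H$ in $L^1_{loc}$. The distributions of $X(t)$ have bounded densities. So a subsequence converges in the same sense along almost every path, and $\frac d{dt}F(X(t),t)=H(X(t),t)$ on its segments. By the commutator lemma of [4], this applies to $F=\rho$ and $H=-\rho\operatorname{div}u$. ∎

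**Normalization.** We use the change of variables

$$\tilde\rho=\underline\rho^{-1}\rho(x_0+rx,t_0+\tau t),\qquad\tilde u=\frac\tau r\,u(x_0+rx,t_0+\tau t),\qquad\tau=\frac{\underline\rho r^2}{\mu}.$$

It preserves the form of (1.1), the ratio $\lambda/\mu$, and the integrals in (1.3) and (1.4). All our assertions are local. So we may assume that

$$\mu=1,\qquad 1\le\rho\le M\ \text{ in }Q_5,\qquad u\in L^\infty_tL^2_x\cap L^2_tH^1_x\subset L^{10/3}(Q_5),$$

and study the points of $B_{1/2}\times(-\frac14,0]$. Put $\nu=2+\lambda>1$.

Constants $C$ depend only on $M$ and $\lambda$. Constants $C_*$ may also depend on $P$, on $f$, and on the above norms of $u$.

**Removal of the pressure.** Fix $\chi\in C_c^\infty(B_5)$ with $\chi=1$ on $B_4$, and set

$$\pi=\nu^{-1}\nabla\Delta^{-1}(\chi P),\qquad v=u-\pi .$$

Then $L\pi=\nabla(\chi P)$, $\operatorname{curl}\pi=0$ and $|\pi|+|\operatorname{div}\pi|\le C_*$. Also $\nabla\pi\in L^\infty_tL^s_x$ for every $s\in(1,\infty)$. The renormalized continuity equation [4] gives

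$$\nu\pi_t=\nabla\Delta^{-1}\big[-\operatorname{div}(\chi Pu)+Pu\cdot\nabla\chi+\chi(P-\rho P')\operatorname{div}u\big]\in L^2_tL^6_x .$$

In particular $\pi$ is Hölder continuous in $(x,t)$. In $Q_4$ we have

$$\partial_t(\rho v)+\operatorname{div}(\rho v\otimes u)=Lv+\rho g,\qquad g=f-\pi_t-u\cdot\nabla\pi,\qquad\|g\|_{L^2_tL^5_x}\le C_* . \tag{2.1}$$

Every weak solution of (2.1) obeys the chain rule.

**Lemma 2.2.** *Let $\mathbb S\in L^2(Q_4)$ satisfy $\operatorname{div}\mathbb S=Lv$. Let $\Phi\in C^2(\mathbb R^3)$ have bounded second derivatives. Then in $Q_4$*

$$\partial_t(\rho\Phi(v))+\operatorname{div}(\rho\Phi(v)u)=\operatorname{div}(\mathbb S^T\Phi'(v))-\mathbb S:\nabla[\Phi'(v)]+\rho g\cdot\Phi'(v). \tag{2.2}$$

*Proof.* Let $F_\epsilon=j_\epsilon*F$ denote mollification in $x$. Put $v^\epsilon=(\rho v)_\epsilon/\rho_\epsilon$ and $u^\epsilon=(\rho u)_\epsilon/\rho_\epsilon$. Then $\partial_t\rho_\epsilon+\operatorname{div}(\rho_\epsilon u^\epsilon)=0$, and

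$$\rho_\epsilon(\partial_t+u^\epsilon\cdot\nabla)v^\epsilon=\operatorname{div}\mathbb S_\epsilon+(\rho g)_\epsilon-\operatorname{div}R_\epsilon,$$

where

$$R_\epsilon(x)=\int j_\epsilon(x-y)\rho(y)\,(v(y)-v^\epsilon(x))\otimes(u(y)-u^\epsilon(x))\,dy .$$

Since $1\le\rho\le M$, Poincaré's inequality gives

$$\operatorname{avg}_{B_\epsilon(x)}|v-v^\epsilon(x)|^2\le C\epsilon^2\operatorname{avg}_{B_\epsilon(x)}|\nabla v|^2,$$

and likewise for $u$. Hence $u^\epsilon\to u$ and $v^\epsilon\to v$ in $L^2_{loc}$, and $\nabla v^\epsilon$ is bounded in $L^2_{loc}$.

When $R_\epsilon$ is differentiated, only the derivative of the kernel contributes, because both differences have zero weighted mean. So locally $\|\nabla R_\epsilon\|_{L^1}\le C\epsilon\|\nabla v\|_{L^2}\|\nabla u\|_{L^2}\to0$.

If $\Phi'$ is bounded, multiply by $\Phi'(v^\epsilon)$ and pass to the limit. This gives (2.2). In general, apply this case to $\Phi(\cdot)\zeta(\cdot/n)$ with a cutoff $\zeta$. These functions have uniformly bounded second derivatives, and $|u||v|^2\in L^1$. So dominated convergence applies. ∎

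**Maximal functions.** In the following definitions all functions are extended by zero outside $Q_4$. Let $\mathcal M$ be the Hardy–Littlewood maximal operator in $x$, and put $\mathcal M_aF=(\mathcal M|F|^a)^{1/a}$. Given a family of paths, define

$$F^*(X,t_0)=\sup_{\tau>0}\frac1\tau\int_{t_0-\tau}^{t_0}|F|(X(t),t)\,dt,\qquad\mathcal NF=\Big[\big((\mathcal M_{9/5}F)^{9/5}\big)^*\Big]^{5/9}.$$

Apply the maximal theorem in $t$ on each path, and use $\rho\le M$. This gives

$$\|F^*\|_{L^s(d\eta\,dt)}\le C_s\|F\|_{L^s}\quad(s>1),\qquad\|\mathcal NF\|_{L^s(d\eta\,dt)}\le C_s\|F\|_{L^s}\quad(s>\tfrac95). \tag{2.3}$$

At a Lebesgue point $x$ of $F$, the Sobolev–Poincaré inequality and a telescoping sum give

$$\Big(\operatorname{avg}_{B_r(x)}|F-F(x)|^{9/2}\Big)^{2/9}\le Cr\,\mathcal M_{9/5}(1_{B_r(x)}\nabla F)(x). \tag{2.4}$$

## 3. The linear system

We use the averaged norms

$$\|F\|_{a,c;r}=\Big(\operatorname{avg}_{(-r^2,0)}\big(\operatorname{avg}_{B_r}|F|^c\big)^{a/c}\Big)^{1/a},$$

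with the abbreviations

$$\|F\|_r=\|F\|_{2,2;r},\qquad\langle F\rangle_r=\|F\|_{\frac95,\frac92;r},\qquad\{F\}_r=\|F\|_{1,2;r}.$$

Let $1\le\rho\le M$, and let $\langle b\rangle_r$ and $\{G\}_r$ be finite. We say that $w\in L^\infty_tL^2_x\cap L^2_tH^1_x$ solves (3.1) in $Q_r$, with drift $b$ and source $G$, if

$$
\begin{aligned}
&\rho_t+\operatorname{div}(\rho b)=0,\qquad(\rho w)_t+\operatorname{div}(\rho w\otimes b)=Lw+\rho G,\\
&\tfrac12(\rho|w|^2)_t+\tfrac12\operatorname{div}(\rho|w|^2b)=\operatorname{div}(\mathbb S^Tw)-\mathbb S:\nabla w+\rho G\cdot w,
\end{aligned} \tag{3.1}
$$

where $\mathbb S=\nabla w+(1+\lambda)(\operatorname{div}w)I$. Three properties follow directly.

- The function $w(ry,r^2t)$ solves (3.1) in $Q_1$, with drift $rb$ and source $r^2G$.
- If $c(t)$ is absolutely continuous and $A$ is a constant matrix, then $w-c(t)-Ay$ solves (3.1) with source $G-c'-Ab$.
- If $X$ is absolutely continuous, then by Lemma 2.2 the function $v(X(t)+y,t)$ solves (3.1) with drift $u-\dot X$ and source $g$. This holds on any cylinder whose image lies in $Q_4$, provided the drift has finite norm.

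**Lemma 3.1.** *If $w$ solves (3.1) in $Q_1$ and $\langle b\rangle_1\le1$, then*

$$\operatorname*{ess\,sup}_{-1/4<t<0}\|w(t)\|_{L^2(B_{1/2})}+\|\nabla w\|_{1/2}+\langle w\rangle_{1/2}\le C(\|w\|_1+\{G\}_1).$$

*Proof.* Let $\phi$ be a cutoff that equals $1$ on $Q_{1/2}$ and vanishes near the parabolic boundary of $Q_1$. Put $W=\phi^{9/2}w$, and let $\mathcal E$ be its norm in $L^\infty_tL^2_x\cap L^2_tH^1_x$. Testing the energy identity with $\phi^9$ gives

$$\mathcal E^2\le C\|w\|_1^2+C\{G\}_1\mathcal E+C\iint|b|\,|w|^{2/9}|W|^{16/9}.$$

The last integral is at most

$$C\langle b\rangle_1\|w\|_1^{2/9}\|W\|_{L^{16/3}_tL^{8/3}_x}^{16/9}\le C\|w\|_1^{2/9}\mathcal E^{16/9}.$$

Young's and Sobolev's inequalities finish the proof. ∎

**Lemma 3.2.** *There are $\theta\in(0,\frac18)$, $\delta\in(0,1)$ and $C_1\ge1$, depending only on $M$ and $\lambda$, with the following property. Let $w$ solve (3.1) in $Q_1$ with $\langle b\rangle_1\le\delta$, and put $N=\|w\|_1+\delta^{-1}\{G\}_1$. Then there are a constant vector $\xi$ and a constant matrix $A$ such that*

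$$|\xi|+|A|\le C_1N,\qquad\|w-\xi-Ay\|_\theta\le\theta^{5/4}N,\qquad\|w-\xi\|_\theta\le\theta^{1/2}N .$$

*Proof.* Consider first a solution of $\rho(y)w_t=Lw$ in $Q_{1/2}$, with $1\le\rho\le M$ and $\|w\|_{1/2}\le 2^{5/2}$. The equation commutes with translations in time. So local energy estimates bound every $\partial_t^jw$ in $L^2_tH^1_x(Q_{3/8})$.

Elliptic regularity then bounds $w$ and $w_t$ in $L^\infty_tW^{2,6}_x(Q_{1/4})$. With $\xi=w(0,0)$ and $A=\nabla w(0,0)$, we obtain

$$|\xi|+|A|\le C_1,\qquad|w-\xi-Ay|\le C_1\theta^{3/2}\quad\text{in }Q_\theta .$$

Fix $\theta$ with $2C_1\theta^{1/4}\le1$. Then the last two inequalities of the lemma hold strictly for this $w$, with $N=1$.

If no $\delta$ works, there are counterexamples $w_n$ with $\|w_n\|_1\le1$ and $\langle b_n\rangle_1+\{G_n\}_1\to0$. By Lemma 3.1, a subsequence converges weakly in $L^2_tH^1_x(Q_{1/2})$ to some $w$. We may also assume that $\rho_n\rightharpoonup\rho$, and then $\rho_t=0$.

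The functions $\rho_n$ and $\rho_nw_n$ are bounded in $L^2$, and their time derivatives are bounded in $L^1_tH^{-3}_x$. By the Aubin–Lions–Simon lemma [16], they are compact in $L^2_tH^{-1}_x$. Hence $\rho_nw_n\rightharpoonup\rho w$. Moreover, $\rho_n|w_n|^2\to\rho|w|^2$ when tested against cutoffs in $y$.

It follows that $\iint_{Q_{1/4}}\rho_n|w_n-w|^2\to0$ and that $\rho w_t=Lw$. This contradicts the first part of the proof. ∎

From now on $\theta$ and $\delta$ are fixed. The next lemma controls the variation of $w$ in time by its oscillation in space.

Fix $\phi\in C_c^\infty(B_1)$ with $0\le\phi\le1$ and $\phi=1$ on $B_{1/2}$. For a solution in $Q_1$ put

$$c(t)=\int\rho\phi^4w\,dy\Big/\int\rho\phi^4\,dy .$$

Test the equation for $w-c$ with $\phi^4$. This shows that $c$ is absolutely continuous and that

$$|c'|\le C\big(\|b\|_{L^2}\|\phi^2(w-c)\|_{L^2}+\|w-c\|_{L^2}+\|G\|_{L^2}\big), \tag{3.2}$$

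with norms taken on $B_1$.

**Lemma 3.3.** *Let $w$ solve (3.1) in $Q_1$ with $\langle b\rangle_1\le1$. Put $m=\langle w-a\rangle_1+\{G\}_1$, where $a=a(t)$ is arbitrary. For a.e. $s\in(-1,0)$ and every constant vector $\xi$,*

$$\operatorname*{ess\,sup}_{s<t<0}\|w(t)-\xi\|_{L^2(B_{1/2})}\le C\big(\|w(s)-\xi\|_{L^2(B_1)}+m\big).$$

*Proof.* Let $\bar w=w-c$, so that $\langle\bar w\rangle_1\le Cm$. Let $y(t)=\int\rho\phi^4|\bar w|^2$. In the energy identity for $\bar w$, the term containing $c'$ vanishes. Therefore

$$
\begin{aligned}
y'&\le C\int\big(\phi^2|\bar w|^2+\phi^3|b||\bar w|^2+\phi^4|G||\bar w|\big)\\
&\le Cy^{1/2}\big(\|\bar w\|_{L^2}+\|G\|_{L^2}\big)+Cy^{3/5}\|b\|_{L^{9/2}}\|\bar w\|_{L^{9/2}}^{4/5}.
\end{aligned}
$$

So $Y=\operatorname{ess\,sup}_{(s,0)}y$ satisfies $Y\le y(s)+CY^{1/2}m+CY^{3/5}m^{4/5}$. Hence $Y\le C(y(s)+m^2)$.

By (3.2), $|c(t)-c(s)|\le C(Y^{1/2}+m)$ for $t>s$. Finally, $y(s)^{1/2}+|c(s)-\xi|\le C\|w(s)-\xi\|_{L^2(B_1)}$. ∎

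**Lemma 3.4.** *Let $w$ solve (3.1) in $Q_1$. Suppose that, for some $a=a(t)$ and all $r\in(0,1]$,*

$$\langle b\rangle_r\le\delta r,\qquad\langle w-a\rangle_r\le\delta r,\qquad\{G\}_r\le\delta. \tag{3.3}$$

*Then there are constants $\xi$ and $A$ such that*

$$\|w-\xi\|_r\le Cr,\qquad\|\nabla w-A\|_r\le Cr^{1/4}\qquad(0<r\le\tfrac14). \tag{3.4}$$

*Moreover, for every $r\in(0,1]$ and a.e. $s\in(-r^2,0)$,*

$$|\xi|\le C\big(\operatorname{avg}_{B_r}|w(s)|^2\big)^{1/2}+Cr. \tag{3.5}$$

*Proof.* Choose $s\in(-1,-\frac12)$ with $\|w(s)-a(s)\|_{L^2}\le C$, and put $\xi_0=a(s)$ and $A_0=0$. Lemma 3.3 gives $\|w-\xi_0\|_{1/2}\le C$.

Let $r_j=\theta^j/2$. Given $\ell_j=\xi_j+A_jy$, put $e_j=r_j^{-5/4}\|w-\ell_j\|_{r_j}$. The function $w-\ell_j$ has source $G-A_jb$. Lemma 3.2, rescaled to $Q_{r_j}$, produces $\ell_{j+1}$ such that

$$e_{j+1}\le N_j:=e_j+r_j^{3/4}(1+|A_j|),$$

$$|\xi_{j+1}-\xi_j|+r_j|A_{j+1}-A_j|\le C_1r_j^{5/4}N_j .$$

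Since $\sum r_j^{1/4}<\infty$, the sequence $e_j+|A_j|$ is bounded by $C$. So $\ell_j$ converges to $\ell=\xi+Ay$, with $|A|\le C$ and $\|w-\ell\|_r\le Cr^{5/4}$ for $r\le\frac12$.

Lemma 3.1, applied to $w-\ell$ on $Q_{2r}$, gives (3.4). It also gives

$$\operatorname*{ess\,sup}_{-r^2<t<0}\ \operatorname{avg}_{B_r}|w(t)-\xi|^2\le Cr^2\qquad(r\le\tfrac14). \tag{3.6}$$

Now let $r\le1$. Lemma 3.3, rescaled to $Q_r$ and applied with the constant vector $0$, gives

$$\operatorname{avg}_{B_{r/2}}|w(t)|^2\le C\operatorname{avg}_{B_r}|w(s)|^2+Cr^2\qquad\text{for a.e. }t>s .$$

Choose such a $t$ larger than $-r^2/16$, and use (3.6) with radius $r/4$. This proves (3.5). ∎

## 4. Proof of Theorem 1.1

We begin with an $\varepsilon$-regularity criterion. For $z\in\overline{Q_2}$ and $r\le1$, put

$$E(z,r)=r\,\|v(z+\cdot)\|_{2,\frac92;r}.$$

**Lemma 4.1.** *There are $\varepsilon_1=\varepsilon_1(M,\lambda)>0$ and $r_1>0$ such that, if $E(z,r)<\varepsilon_1$ for some $r\le r_1$, then $u$ is Hölder continuous near $z$.*

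*Proof.* The inequality persists for points $z'$ near $z$ with time coordinate at most $0$. Rescale $Q_r(z')$ to $Q_1$. Then $w=rv$ solves (3.1) with $b=w+r\pi$ and $G=r^3g$. By (2.1), for $r_1$ small,

$$|r\pi|\le\varepsilon_1,\qquad s^2\{G\}_s\le C_*r^{7/5}s^{2/5}\le\delta\varepsilon_1s^{2/5}\qquad(0<s\le1).$$

Let $s_j=\theta^j$ and $\xi_0=0$. Fix $C_2\ge1$ with $\theta^{1/2}(C_2+1)\le C_2\theta^{2/5}$. We construct constants $\xi_j$ by induction so that

$$\langle b\rangle_{s_j}\le\delta,\qquad\|w-\xi_j\|_{s_j}\le C_2\varepsilon_1s_j^{2/5}.$$

These inequalities hold for $j=0$ if $2\varepsilon_1\le\delta$. Assume that they hold up to $j$. Lemma 3.2 gives $\xi_{j+1}$ that satisfies the second inequality, with $|\xi_{j+1}-\xi_j|\le C\varepsilon_1s_j^{2/5}$. In particular $|\xi_j|\le C\varepsilon_1$.

Lemma 3.1 gives $\langle w-\xi_j\rangle_{s_{j+1}}\le C\varepsilon_1$. Hence $\langle b\rangle_{s_{j+1}}\le C\varepsilon_1\le\delta$ if $\varepsilon_1$ is small. This completes the induction.

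Campanato's criterion shows that $v$ is Hölder continuous near $z$. So is $u=v+\pi$. ∎

In particular, $u$ is Hölder continuous in any relatively open set in which $v\in L^s_{x,t}$ for some $s>5$. We obtain such a bound from an energy estimate with truncated weights.

For $\alpha\in(0,1]$ and $n\ge1$, put

$$\omega(s)=\Big(\frac{1+s^2}{1+s^2/n^2}\Big)^{\alpha/2},\qquad\mathcal V(a)=\omega(|a|)a,\qquad V=\mathcal V(v).$$

We write $\omega$ for $\omega(|v|)$. Then $1\le\omega\le n$ and $0\le s\omega'(s)\le\alpha\omega(s)$. Uniformly in $n$,

$$\omega(ks)\le k\omega(s)\ \ (k\ge1),\qquad\omega^2\le2(1+|V|),\qquad|V|\le|v|+|v|^2,\qquad|\nabla V|\le2\omega|\nabla v|. \tag{4.1}$$

Since $\omega$ is nondecreasing,

$$(\mathcal V(a')-\mathcal V(a))\cdot(a'-a)\ge\tfrac12\big(\omega(|a|)+\omega(|a'|)\big)|a'-a|^2 .$$

Therefore

$$\omega(|a|+|a'-a|)\,|a'-a|\le6\,|\mathcal V(a')-\mathcal V(a)|. \tag{4.2}$$

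The main step is the next estimate. Let $\mathcal B=\operatorname{div}$ under (1.3), and $\mathcal B=\operatorname{curl}$ under (1.4).

**Proposition 4.2.** *Assume (1.3) or (1.4), with $\varepsilon$ small in terms of $M$ and $\lambda$. Then for $1\le R<R'\le2$, uniformly in $n$,*

$$\iint_{Q_R}\omega^2|\mathcal Bv|^2\le C\varepsilon^{2/9}\iint_{Q_{R'}}|\nabla V|^2+\frac{C_*}{(R'-R)^4}\Big(1+\|V\|_{L^3(Q_{R'})}\Big).$$

*Proof.* Let $\sigma=(R'-R)/2$. We consider pairs $(X,t_0)$ with $z=(X(t_0),t_0)\in Q_R$. Define

$$K=\mathcal N(1_{Q_{R'}}\nabla V),\qquad\Theta=\mathcal N(\nabla\pi)+\big((\mathcal M_2g)^*\big)^{2/3}+\sigma^{-1}|u|^*+\sigma^{-2}.$$

We have $\|\mathcal M_2g\|_{L^2(Q_4)}\le C\|g\|_{L^2_tL^5_x}$. So by (2.1) and (2.3), on the set of these pairs,

$$\|K\|_{L^2(d\eta\,dt)}\le C\|\nabla V\|_{L^2(Q_{R'})},\qquad\|\Theta\|_{L^3(d\eta\,dt)}\le C_*\sigma^{-2}. \tag{4.3}$$

After discarding a null set of pairs, we may assume the following.

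- The path $X$ is differentiable at $t_0$, and the distribution of the paths at time $t_0$ is $\rho(x,t_0)dx$ on $B_5$.
- The point $z$ is a parabolic Lebesgue point of $v$ and $\nabla v$.
- The quantity $\mathcal N(\nabla v)+\Theta$ is finite.
- For a.e. $t$ with $(X(t),t)\in Q_4$, the point $X(t)$ is a Lebesgue point of $v(\cdot,t)$, $\pi(\cdot,t)$ and $V(\cdot,t)$.

We shall prove that

$$\omega(|v(z)|)\,|\mathcal Bv(z)|\le C\varepsilon^{1/9}K+C_*\,\omega(|v(z)|)\,\Theta. \tag{4.4}$$

*Step 1: choice of the scale.* Let

$$\mathcal Q_r=\{(x,t):\ t_0-r^2<t<t_0,\ |x-X(t)|<r\}.$$

Let $h_0$ be the largest $r\le\sigma$ such that $|X(t)-X(t_0)|\le\sigma$ on $[t_0-r^2,t_0]$. Then $\mathcal Q_{h_0}\subset Q_{R'}$. Either $h_0=\sigma$, or $\sigma\le h_0^2|u|^*$. In both cases $h_0^{-2}\le\Theta$.

For $r\le h_0$, we take the norms of Section 3 in the variables $(x-X(t),\,t-t_0)$. Put

$$[F]_r=r^{-1}\big\langle F-F(X(t),t)\big\rangle_r,\qquad\Lambda(r)=[v]_r+[\pi]_r+\{g\}_r^{2/3}.$$

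By (2.4),

$$[v]_r\le C\mathcal N(\nabla v),\qquad[\pi]_r+\{g\}_r^{2/3}\le C\Theta. \tag{4.5}$$

So $\Lambda$ is bounded. It is also continuous on $(0,h_0]$. Let $h$ be the largest number in $(0,h_0]$ such that

$$\sup_{0<r\le h}\Lambda(r)\le\delta h^{-2}. \tag{4.6}$$

If $h<h_0$, equality holds in (4.6).

Consider

$$w(y,t)=h\,v\big(X(t_0+h^2t)+hy,\ t_0+h^2t\big).$$

It solves (3.1) in $Q_1$, with drift $h(u-\dot X)$ and source $h^3g$. Since $\dot X=u(X,t)$, condition (4.6) gives (3.3) with $a(t)=w(0,t)$. So Lemma 3.4 applies.

Since $X$ is differentiable at $t_0$, we have $\mathcal Q_r\subset Q_{2r}(z)$ for small $r$. The constants in Lemma 3.4 are therefore $\xi=hv(z)$ and $A=h^2\nabla v(z)$. In the original variables we obtain

$$\operatorname{avg}_{\mathcal Q_r}|\nabla v-\nabla v(z)|\le Ch^{-2}(r/h)^{1/4}\qquad(r\le h/4). \tag{4.7}$$

For $r\le h$ and a.e. $s\in(t_0-r^2,t_0)$, we also obtain

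$$|v(z)|\le C\Big(\operatorname{avg}_{B_r(X(s))}|v(s)|^2\Big)^{1/2}+Crh^{-2}. \tag{4.8}$$

*Step 2: $\mathcal Bv(z)$ is small compared with $h^{-2}$.* Let $r=\varepsilon^{4/9}h\le h/8$. Let $\Gamma$ be the set of paths $Y$ with $|Y(t_0)-X(t_0)|<r$. Then $\eta(\Gamma)\ge|B_r|$. Let $\Gamma'\subset\Gamma$ consist of the paths with $|Y-X|<2r$ on $[t_0-r^2,t_0]$.

A path in $\Gamma\setminus\Gamma'$ moves a distance at least $r$ relative to $X$ while it is in $\mathcal Q_{2r}$. Hence, by (4.6),

$$\eta(\Gamma\setminus\Gamma')\le\frac Mr\iint_{\mathcal Q_{2r}}|u-\dot X|\le Cr^3(r/h)^2\le\tfrac12|B_r|$$

for small $\varepsilon$. So $\eta(\Gamma')\ge\frac12|B_r|$.

For almost every $Y\in\Gamma'$, the hypothesis and the bound $|\mathcal B\pi|\le C_*$ give

$$r^2|\mathcal Bv(z)|\le\varepsilon+C_*r^2+C\int_{t_0-r^2}^{t_0}|\nabla v(Y(t),t)-\nabla v(z)|\,dt .$$

Average over $\Gamma'$, and use $\rho\le M$ and (4.7). This gives

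$$|\mathcal Bv(z)|\le\varepsilon r^{-2}+C_*+Ch^{-2}(r/h)^{1/4}\le C\varepsilon^{1/9}h^{-2}+C_* . \tag{4.9}$$

*Step 3: a weighted bound for $h^{-2}$.* We claim that

$$\omega(|v(z)|)\,h^{-2}\le CK+C\omega(|v(z)|)\,\Theta. \tag{4.10}$$

This is clear if $h=h_0$. Otherwise there is $r\le h$ with $\Lambda(r)\ge\frac34\delta h^{-2}$. If $[\pi]_r+\{g\}_r^{2/3}\ge\frac14\delta h^{-2}$, the claim follows from (4.5). So we may assume that $[v]_r\ge\frac12\delta h^{-2}$.

For $s\in I=(t_0-r^2,t_0)$, put

$$a(s)=v(X(s),s),\qquad o(s)=\Big(\operatorname{avg}_{B_r(X(s))}|v(s)-a(s)|^{9/2}\Big)^{2/9}.$$

The part of the ball where $|v-a|\ge o/2$ carries at least half of this norm. So (4.1), (4.2) and (2.4) give

$$\omega(|a(s)|+o(s))\,o(s)\le Cr\,\mathcal M_{9/5}(1_{Q_{R'}}\nabla V)(X(s),s). \tag{4.11}$$

Let $J=\{s\in I:\ o(s)\ge\frac14\delta rh^{-2}\}$. The lower bound on $[v]_r$ implies

$$\big(\operatorname{avg}_I1_J\,o^{9/5}\big)^{5/9}\ge\tfrac14\delta rh^{-2}. \tag{4.12}$$

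For a.e. $s\in J$, (4.8) gives $|v(z)|\le C(|a(s)|+o(s))$. So for these $s$ the weight in (4.11) may be replaced by $\omega(|v(z)|)$. Take the averaged $L^{9/5}$ norm in $s$, and use (4.12). We obtain $\omega(|v(z)|)h^{-2}\le CK$, which proves (4.10).

Now (4.9), (4.10) and $\Theta\ge1$ give (4.4). Square (4.4) and integrate with respect to $d\eta\,dt_0$. The proposition follows from $1\le\rho\le M$, $\omega^2\le2(1+|V|)$, Hölder's inequality and (4.3). ∎

We can now close the energy estimate. Put $V_\alpha=(1+|v|^2)^{\alpha/2}v$.

**Proposition 4.3.** *We have $V_\alpha\in L^{10/3}(Q_1)$ and $\nabla V_\alpha\in L^2(Q_1)$ in each of the following cases:*

*(A) $\alpha=1$, and (1.3) or (1.4) holds with $\varepsilon\le\varepsilon_0(M,\lambda)$;*

*(B) $0<\alpha\le1$ and $\alpha<1/(\kappa-1)$.*

*Proof.* In case (B), constants may depend on $\alpha$. For $R\in[1,2]$, let

$$\mathcal H(R)=\operatorname*{ess\,sup}_{-R^2<t<0}\int_{B_R}|V|^2+\iint_{Q_R}\omega^2|\nabla v|^2 .$$

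This is finite because $\omega\le n$. By Sobolev's inequality, $\|V\|_{L^{10/3}(Q_R)}^2\le C\mathcal H(R)$.

We apply Lemma 2.2 with

$$\Phi(a)=\int_0^{|a|}\omega(s)^2s\,ds .$$

Then $\Phi'(v)=\omega^2v$ and $\frac14|V|^2\le\Phi(v)\le\frac12|V|^2$. Put $\beta=2|v|\omega'/\omega\in[0,2\alpha]$ and $\hat v=v/|v|$.

For $\mathbb S=\nabla v+(1+\lambda)(\operatorname{div}v)I$, the dissipation $\mathcal I=\mathbb S:\nabla(\omega^2v)$ is

$$\mathcal I=\omega^2\Big[|\nabla v|^2+\beta|\nabla|v||^2+(1+\lambda)\big((\operatorname{div}v)^2+\beta\operatorname{div}v\ \hat v\cdot\nabla|v|\big)\Big].$$

Under (1.3), we use $\mathcal I\ge\omega^2(\frac12|\nabla v|^2-C|\operatorname{div}v|^2)$.

Under (1.4), we take instead $\mathbb S=\nu\nabla v+(1+\lambda)(\nabla v^T-\nabla v)$, whose divergence is also $Lv$. This gives $\mathcal I\ge\omega^2(\frac12|\nabla v|^2-C|\operatorname{curl}v|^2)$.

In case (B), completing the square in $\operatorname{div}v$ gives

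$$\mathcal I\ge\omega^2\Big[|\nabla v|^2-\Big(\tfrac14(1+\lambda)\beta^2-\beta\Big)|\nabla|v||^2\Big]\ge c\,\omega^2|\nabla v|^2,\qquad c>0 .$$

Indeed, $1+\lambda=\kappa^2-1$. So the inequality $\frac14(1+\lambda)\beta^2<1+\beta$ is equivalent to $\beta<2/(\kappa-1)$.

Let $1\le R<R'\le2$ and $R''=(R+R')/2$. Test (2.2) with $\phi^2$, where $\phi=1$ on $Q_R$ and $\phi$ vanishes near the parabolic boundary of $Q_{R''}$. We get

$$\mathcal H(R)\le C\iint_{Q_{R''}}\omega^2|\mathcal Bv|^2+\frac C{(R'-R)^2}\iint_{Q_{R'}}(1+|u|)|V|^2+C\iint_{Q_{R'}}|g|\,\omega|V| .$$

The first term is absent in case (B).

By (4.1), $\|V\|_{L^{5/3}}\le C_*$. Hence, on $Q_{R'}$,

$$\iint(1+|u|)|V|^2\le C_*\|V\|_{L^{20/7}}^2\le C_*\|V\|_{L^{5/3}}^{1/3}\|V\|_{L^{10/3}}^{5/3}\le C_*\mathcal H(R')^{5/6},$$

$$\iint|g|\,\omega|V|\le C\|g\|_{L^2}\big\|1+|V|\big\|_{L^3}^{3/2}\le C_*\big(1+\mathcal H(R')^{3/4}\big).$$

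In case (A), apply Proposition 4.2 with the radii $R''$ and $R'$. This gives

$$\mathcal H(R)\le C\varepsilon^{2/9}\mathcal H(R')+C_*(R'-R)^{-4}\big(1+\mathcal H(R')^{5/6}\big).$$

In case (B), the same inequality holds without the first term.

Fix $\varepsilon_0$ so that Proposition 4.2 applies and $C\varepsilon_0^{2/9}\le\frac14$. By Young's inequality,

$$\mathcal H(R)\le\tfrac12\mathcal H(R')+C_*(R'-R)^{-24}.$$

The standard iteration lemma [6, Chapter V, Lemma 3.1] gives $\mathcal H(1)\le C_*$, uniformly in $n$. Letting $n\to\infty$ finishes the proof. ∎

*Proof of Theorem 1.1 (i).* Case (A) gives $v\in L^{20/3}(Q_1)$. So $E(z,r)\le C_*r^{1/4}$ for $z\in\overline{Q_{1/2}}$ and $r\le\frac12$. Lemma 4.1 applies. ∎

*Proof of Theorem 1.1 (ii).* By Lemma 4.1, $u$ is locally Hölder continuous. So we may normalize so that it is Hölder continuous on $\overline{Q_5}$. Constants may now depend on its Hölder norm.

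Following Lions [13], put

$$Z=\Delta^{-1}\operatorname{div}(\chi\rho u),\qquad\mathcal R_{ij}=\partial_i\partial_j\Delta^{-1}.$$

Multiply the momentum equation by $\chi$ and apply $\Delta^{-1}\operatorname{div}$. In $Q_3$ we get

$$(\partial_t+u\cdot\nabla)Z=\nu\operatorname{div}u+\big[u_i\mathcal R_{ij}(\chi\rho u_j)-\mathcal R_{ij}(\chi\rho u_iu_j)\big]+H .$$

Here $H$ consists of $-P$, of $\Delta^{-1}\operatorname{div}(\chi\rho f)$, and of Newtonian potentials of distributions supported in $\operatorname{supp}\nabla\chi$. Hence

$$\|H(t)\|_{L^\infty(B_3)}\le C_*\big(1+\|u(t)\|_{H^1(B_5)}\big),$$

so $H\in L^2_tL^\infty_x$. The bracket is bounded by $C_*\int_{B_5}|u(x,t)-u(y,t)|\,|x-y|^{-3}dy\le C_*$.

Since $Z\in L^\infty_tW^{1,6}_x$ and $Z_t\in L^2(Q_3)$, the function $Z$ is locally Hölder continuous up to $t=0$. The argument of Lemma 2.1 applies to $F=Z$. So along the segments in $Q_2$ of almost every path,

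$$\nu\Big|\int_s^t\operatorname{div}u\,d\tau\Big|\le|Z(X(t),t)-Z(X(s),s)|+C_*|t-s|^{1/2}.$$

The paths have bounded speed, so the right side is at most $C_*|t-s|^\beta$ for some $\beta>0$. ∎

## 5. Proof of Theorem 1.2

Hölder continuity in $\mathcal G\setminus\Sigma$ follows from Lemma 4.1.

If $\lambda<7\mu$, then $\kappa<3$. So case (B) of Proposition 4.3 allows some $\alpha>\frac12$. Then $v\in L^s(Q_1)$ with $s=\frac{10}3(1+\alpha)>5$, and Lemma 4.1 shows that there are no singular points.

Now let $\kappa\ge3$, and fix $0<\alpha<1/(\kappa-1)\le\frac12$. By Proposition 4.3, $\nabla V_\alpha\in L^2(Q_1)$.

**Lemma 5.1.** *A point $z\in\overline{Q_{1/2}}$ is regular if*

$$\lim_{r\to0}r^{2\alpha-1}\iint_{Q_r(z)}|\nabla V_\alpha|^2=0. \tag{5.1}$$

*Proof.* Translate $z$ to the origin. Put $E(r)=E(z,r)$ and

$$D(r)=r\,\big\|v-\operatorname{avg}_{B_r}v\big\|_{2,\frac92;r}.$$

Letting $n\to\infty$ in (4.2) gives $|v(x)-v(y)|^{1+\alpha}\le6|V_\alpha(x)-V_\alpha(y)|$. So the Sobolev–Poincaré and Jensen inequalities yield

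$$D(r)\le C\Big(r^{2\alpha-1}\iint_{Q_r}|\nabla V_\alpha|^2\Big)^{1/(2+2\alpha)}\longrightarrow0 .$$

Rescale $Q_r$ to $Q_1$, with $w=rv$, $b=ru$ and $G=r^3g$. Let $c(t)$ be the weighted mean of $w$. For small $r$, (3.2) gives

$$\int_{-1}^0|c'|\,dt\le C(1+E(r))D(r)+C_*r^{7/5},\qquad\sup|c|\le CE(r)+\int_{-1}^0|c'|\,dt .$$

For $\tau\in(0,1)$, we have $E(\tau r)\le\tau\sup|c|+C_\tau D(r)$. Fix $\tau$ with $C\tau\le\frac14$. Since $D(r)\to0$, we obtain

$$E(\tau r)\le\tfrac12E(r)+o(1)\qquad(r\to0).$$

So $E(\tau^jr)\to0$ as $j\to\infty$, and Lemma 4.1 applies. ∎

By the Vitali covering argument of [2], the set where (5.1) fails has zero $(1-2\alpha)$-dimensional parabolic Hausdorff measure. Countably many normalized cylinders cover $\mathcal G$. Letting $\alpha\uparrow1/(\kappa-1)$ gives

$$\dim(\Sigma\cap\mathcal G)\le1-\frac2{\kappa-1}=\frac{\kappa-3}{\kappa-1}.$$

This proves Theorem 1.2. ∎

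## References

1. L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.
2. L. Caffarelli, R. Kohn, L. Nirenberg, Partial regularity of suitable weak solutions of the Navier–Stokes equations, *Comm. Pure Appl. Math.* 35 (1982).
3. H. J. Choe, M. Yang, Blow up criteria for the compressible Navier–Stokes equations, arXiv:1705.05132.
4. R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989).
5. E. Feireisl, A. Novotný, H. Petzeltová, On the existence of globally defined weak solutions to the Navier–Stokes equations, *J. Math. Fluid Mech.* 3 (2001).
6. M. Giaquinta, *Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems*, Princeton University Press, 1983.
7. Y. Gu, X. Huang, Implosion for the three-dimensional full compressible Navier–Stokes equations, arXiv:2612.07259.
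8. D. Hoff, Global solutions of the Navier–Stokes equations for multidimensional compressible flow with discontinuous initial data, *J. Differential Equations* 120 (1995).
9. X. Huang, J. Li, Z. Xin, Blowup criterion for the compressible flows with vacuum states, arXiv:1004.5469.
10. X. Huang, J. Li, Z. Xin, Serrin type criterion for the three-dimensional viscous compressible flows, arXiv:1004.4748.
11. Z. Lei, X. Ren, A simplified proof of finite-time blowup of Navier–Stokes with smooth forcing, arXiv:2611.41379.
12. F. Lin, A new proof of the Caffarelli–Kohn–Nirenberg theorem, *Comm. Pure Appl. Math.* 51 (1998).
13. P.-L. Lions, *Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models*, Oxford University Press, 1998.
14. F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid I, II, *Ann. of Math.* 196 (2022).
15. G. Ponce, Remarks on a paper by J. T. Beale, T. Kato, and A. Majda, *Comm. Math. Phys.* 98 (1985).
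16. J. Simon, Compact sets in the space $L^p(0,T;B)$, *Ann. Mat. Pura Appl.* 146 (1987).
17. Y. Sun, C. Wang, Z. Zhang, A Beale–Kato–Majda blow-up criterion for the 3-D compressible Navier–Stokes equations, arXiv:1001.1247.
18. A. Vasseur, Higher derivatives estimate for the 3D Navier–Stokes equation, arXiv:0904.2422.
19. H. Wen, C. Zhu, Blow-up criterions of strong solutions to 3D compressible Navier–Stokes equations with vacuum, arXiv:1111.2657.
20. J. Yang, Construction of maximal functions associated with skewed cylinders generated by incompressible flows and applications, arXiv:2008.05588.
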